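\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\av}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}[section]
\newtheorem{claim}{Claim}

\title{Ces\`aro means and maximal functions\\ in spaces of finite cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every absolutely Ces\`aro bounded operator on $L^p$, $1<p<2$, is $p$-absolutely Ces\`aro bounded, and even $r$-absolutely Ces\`aro bounded for some $r>p$. This answers a question of Arnold; the conclusion for $r=p$ was known under positivity assumptions. On every Banach space of type $p>1$ we obtain $\|T^n\|=O(n^{1/p-\e})$, which is the optimal form of the bound. The method also applies to the Hardy--Littlewood maximal operator $M$. If $M$ is bounded on a Banach function space of finite cotype, then it is bounded on the associate space, which proves the duality conjecture for $M$. As a consequence, a Banach function space is UMD if and only if it has finite cotype and the Hardy--Littlewood property. Finally, we give a superreflexive Musielak--Orlicz space which satisfies Diening's averaging condition and on which $M$ is unbounded.
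\end{abstract}

\section{Introduction}

Let $X$ be a real or complex Banach space and let $B(X)$ be the algebra of its bounded operators. We write $|A|$ for the cardinality of a set of integers, or for the Lebesgue measure of a subset of $\RR^d$. By $(\epsilon_k)$ we denote independent random signs.

\begin{definition}
Let $1\le r<\infty$ and $1\le p\le 2\le q<\infty$.
\begin{enumerate}
\item $T\in B(X)$ is \emph{$r$-absolutely Ces\`aro bounded} ($r$-ACB) with constant $C\ge1$ if
$$
\frac1N\sum_{n=0}^{N-1}\|T^nx\|^r\le C^r\|x\|^r\qquad(x\in X,\ N\in\NN).
$$
For $r=1$ we say that $T$ is \emph{absolutely Ces\`aro bounded} (ACB).
\item $X$ has \emph{type $p$} with constant $\tau$ if $\EE\|\sum\epsilon_kx_k\|\le\tau(\sum\|x_k\|^p)^{1/p}$ for all finite families in $X$.
\item $X$ has \emph{cotype $q$} with constant $\gamma\ge 1$ if $(\sum\|x_k\|^q)^{1/q}\le\gamma\,\EE\|\sum\epsilon_kx_k\|$ for all finite families in $X$.
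\end{enumerate}
\end{definition}

Three classical facts will be used. For $1\le p<\infty$, the space $L^p$ has type $\min\{p,2\}$. A space of type $p>1$ has finite cotype \cite{MP}. For $1\le p\le2$, every real $L^p$ space is isometric to a subspace of an $L^1$ space \cite{BDK}.

\begin{remark}\label{known}
\begin{enumerate}
\item An $r$-ACB operator is ACB and satisfies $\|T^n\|=O(n^{1/r})$.
\item Berm\'udez, Bonilla, M\"uller and Peris \cite{BBMP} proved that ACB operators satisfy $\|T^n\|=o(n)$, and $\|T^n\|=o(n^{1/2})$ on Hilbert spaces. For each $0<\alpha<1/p$ they constructed an ACB weighted shift on $\ell^p$ with $\|T^n\|=(n+1)^\alpha$.
\item Cohen, Cuny, Eisner and Lin \cite{CCEL} improved these bounds to $O(n^{1-\e})$ and $O(n^{1/2-\e})$, and showed that ACB operators on Hilbert spaces are $2$-ACB. Growth estimates in terms of type and cotype were introduced by Cuny \cite{Cu}.
\item Abbar, Arnold and Coine \cite{AAC} proved that positive ACB operators on $L^p$ are $p$-ACB. For $p>2$ this fails without positivity, see \cite{Cu,AAC}.
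\item Arnold \cite{Ar2} weakened positivity to individual eventual positivity. He also showed that every ACB operator on $L^p$, $1<p<2$, is $r$-ACB for all $r<p$. The constants obtained there need not stay bounded as $r\uparrow p$.
\end{enumerate}
\end{remark}

The remaining case is the subject of \cite[Question 8.1]{Ar2}.

\begin{question}\label{q1}
Let $1<p<2$. Must an ACB operator on $L^p$ be $p$-ACB?
\end{question}

We also consider averages over cubes $Q\subset\RR^d$ with sides parallel to the axes. Put $\av f_Q=|Q|^{-1}\int_Qf$, and let $Mf=\sup_Q\av{|f|}_Q\one_Q$ be the Hardy--Littlewood maximal function.

\begin{definition}
\begin{enumerate}
\item A \emph{Banach function space} over a $\sigma$-finite measure space is a Banach space $Y$ of measurable functions which contains a strictly positive function, has the Fatou property, and is such that $|g|\le|f|$ and $f\in Y$ imply $g\in Y$ and $\|g\|\le\|f\|$.
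\item Its \emph{associate space} $Y'$ is defined by the norm $\|u\|_{Y'}=\sup\{\int|fu|:\|f\|_Y\le1\}$. One has $Y''=Y$.
\item A space $Y$ over $\RR^d$ satisfies \emph{condition $\mathcal A$} if the operators $f\mapsto\sum_{Q\in\mathcal P}\av f_Q\one_Q$ are bounded on $Y$, uniformly over all families $\mathcal P$ of pairwise disjoint cubes.
\end{enumerate}
\end{definition}

Such a space has finite cotype if and only if it is $s$-concave for some $s<\infty$. If it is $r$-convex for some $r>1$, then $Y'$ has finite cotype. See \cite[Sections 1.d and 1.f]{LT}.

Diening \cite{Di} proved that, for $Y=L^{p(\cdot)}(\RR^d)$ with $1<\inf p\le\sup p<\infty$, the boundedness of $M$ on $Y$, its boundedness on $Y'$ and condition $\mathcal A$ are all equivalent. Lerner \cite{Le1,Le2} extended the first equivalence to a class of weighted variable Lebesgue spaces and gave criteria for it in general. This leads to two questions about an $r$-convex and $s$-concave space $Y$, where $1<r\le s<\infty$.

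\begin{question}\label{q2}
Is $M$ bounded on $Y$ if and only if it is bounded on $Y'$?
\end{question}

\begin{question}\label{q3}
Does condition $\mathcal A$ imply that $M$ is bounded on $Y$?
\end{question}

The positive answer to Question \ref{q2} is the duality conjecture for the maximal operator; we refer to Nieraeth \cite{Ni} for the conjecture and for partial results. For Musielak--Orlicz spaces, Question \ref{q3} goes back to \cite{Di}, where the boundedness of $M$ is derived from a stronger condition (see also \cite[Chapter 5]{DHHR} and \cite{Ni}). We are not aware of earlier answers to either question.

Our starting point is the proof of the Hilbert space estimates in \cite{BBMP}. There the hypothesis is applied to a sum of orbit vectors with rotating coefficients. A large value of the orbit is shown to force a fixed contribution from each dyadic block that precedes it, and orthogonality adds up these contributions. We keep this scheme and replace orthogonality by cotype. For Question \ref{q1}, the single large value becomes an arbitrary level set, whose parts may live on unrelated scales. The new ingredient is a Poisson sampling of the orbit. Its expected norm is a concave function of the intensity, and this allows us to combine estimates made at different scales. For Question \ref{q2}, the blocks become generations of stopping cubes.

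Section 2 contains the bound $\|T^n\|=O(n^{1/p-\e})$ for spaces of type $p$ (Theorem \ref{growth}) and the positive answer to Question \ref{q1} (Theorem \ref{main}). In Section 3 we answer Question \ref{q2} positively and deduce a characterization of UMD function spaces. Section 4 gives a negative answer to Question \ref{q3}.

\section{Absolutely Ces\`aro bounded operators on $L^p$}

In this section all intervals are intervals of integers. We fix an ACB operator $T\in B(X)$ with constant $C$. Given $x\in X$ with $\|x\|\le1$ and a finitely supported real sequence $c=(c_k)_{k\ge0}$, put
$$
[c]:=\EE\Bigl\|\sum_k\epsilon_kc_kT^kx\Bigr\| .
$$
This is a seminorm. It is even in each coordinate, and hence increasing in each $|c_k|$.

Let $\xi=(\xi_k)_{k\ge0}$ be independent, identically distributed, nonnegative and square integrable random variables, independent of the signs. The choice $\xi_k\equiv1$ is allowed.

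\begin{lemma}\label{transport}
\begin{enumerate}
\item Let $A\neq\emptyset$ and $B$ be finite sets of nonnegative integers, and let $\ell\in\NN$ satisfy $0\le m-k<\ell$ for all $k\in A$ and $m\in B$. Then
$$
\EE[\xi\one_B]\le\frac{C\ell}{|A|}\,\EE[\xi\one_A].
$$
\item If $X$ has type $p$ with constant $\tau$, then for all $N\in\NN$,
$$
\EE[\xi\one_{[N,4N)}]\le16C^2\tau\,(N\,\EE\xi_0^p)^{1/p}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
{\it (1)} Let $y=\sum_{k\in A}\epsilon_k\xi_kT^kx$. The law of $(\epsilon_k\xi_k)$ is shift invariant, so $\EE[\xi\one_{A+n}]=\EE\|T^ny\|$. Since $|A|\one_B\le\sum_{n=0}^{\ell-1}\one_{A+n}$, we get
$$
|A|\,\EE[\xi\one_B]\le\sum_{n=0}^{\ell-1}\EE\|T^ny\|\le C\ell\,\EE\|y\|=C\ell\,\EE[\xi\one_A].
$$

{\it (2)} The set $A=\{0\le k<N:\|T^kx\|\le2C\}$ has at least $N/2$ elements. The type inequality and Jensen's inequality give $\EE[\xi\one_A]\le2C\tau(N\,\EE\xi_0^p)^{1/p}$. Apply (1) with $\ell=4N$.
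\end{proof}

The next elementary lemma turns a gain at each scale into geometric decay. Iterations of this kind were applied to powers of operators in \cite{CCEL,Ar1,CLR}.

\begin{lemma}\label{decay}
Let $D>1$ and $1\le q<\infty$. Suppose that $b_0,\dots,b_J\ge0$ satisfy $(\sum_{i\ge j}b_i^q)^{1/q}\le Db_j$ for all $j$. Then $b_j\le D\theta^jb_0$, where $\theta=(1-D^{-q})^{1/q}<1$.
\end{lemma}

\begin{proof}
For $t_j=\sum_{i\ge j}b_i^q$ we have $t_{j+1}=t_j-b_j^q\le\theta^qt_j$. Hence $b_j^q\le t_j\le\theta^{qj}D^qb_0^q$.
\end{proof}

We first treat a single large value of the orbit.

\begin{theorem}\label{growth}
Let $X$ have type $p$, $1<p\le2$, and let $T\in B(X)$ be ACB. Then $\|T^n\|=O(n^{1/p-\e})$ for some $\e>0$.
\end{theorem}

\begin{proof}
Let $X$ have cotype $q<\infty$ with constant $\gamma$. Fix $x$ with $\|x\|\le1$ and $n\ge2$, and choose $N=2^J$ with $2N\le n<4N$. For $0\le j\le J$ put
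$$
B_j=(n-2^{J-j},n],\qquad A_j=B_j\setminus B_{j+1},\qquad b_j=[\one_{B_j}],
$$
where $B_{J+1}=\emptyset$. Part (1) of Lemma \ref{transport}, with $\xi\equiv1$, gives $[\one_{B_{j+1}}]\le2C[\one_{A_j}]$. So $b_j\le3C[\one_{A_j}]$.

The vectors $y_i=\sum_{k\in A_i}\epsilon_kT^kx$ are independent and symmetric. By Minkowski's inequality and cotype,
$$
\Bigl(\sum_{i\ge j}b_i^q\Bigr)^{1/q}\le3C\,\EE\Bigl(\sum_{i\ge j}\|y_i\|^q\Bigr)^{1/q}\le3C\gamma\,\EE\Bigl\|\sum_{i\ge j}y_i\Bigr\|=3C\gamma\,b_j .
$$
Apply Lemma \ref{decay} with $D=3C\gamma$, and write $\theta=2^{-\e}$. Since $B_0\subset[N,4N)$, part (2) of Lemma \ref{transport} yields
$$
\|T^nx\|=b_J\le DN^{-\e}b_0\le16C^2\tau D\,N^{1/p-\e}.
$$
As $n/4<N\le n/2$, the result follows.
\end{proof}

We now pass to level sets. The following theorem is the main result of this section.

\begin{theorem}\label{main}
Let $X$ have type $p$, $1\le p\le2$, and suppose that $X$ is isomorphic, as a real space, to a subspace of an $L^1$ space. Then every ACB operator $T\in B(X)$ is $r$-ACB for some $r>p$.
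\end{theorem}

\begin{proof}
The hypotheses and the conclusion are stable under renorming. So we may assume that $X$ is a subspace of a real space $L^1(\mu)$. Fix $x$ with $\|x\|\le1$ and write $f_k=T^kx\in L^1(\mu)$.

For a finitely supported sequence $\nu=(\nu_k)_{k\ge0}$ of nonnegative numbers, let $\eta_k$ be independent Poisson variables with means $\nu_k$, and define
$$
\Phi(\nu):=\EE\int\Bigl(\sum_k\eta_kf_k^2\Bigr)^{1/2}d\mu .
$$
Let $\sigma>0$, and let each $\xi_k$ be the square root of a Poisson variable of mean $\sigma$. Then $\EE\xi_0^p\le\EE\xi_0^2=\sigma$. Khintchine's inequality gives, for every finite set $A$,
\begin{equation}\label{khin}
\EE[\xi\one_A]\le\Phi(\sigma\one_A)\le2\,\EE[\xi\one_A].
\end{equation}
The proof is divided into four claims.

\begin{claim}\label{c1}
The function $\Phi$ is increasing and concave, and
$$
\Phi\bigl(\nu^{(1)}+\dots+\nu^{(J)}\bigr)\ge\Bigl(\sum_{j=1}^J\Phi(\nu^{(j)})^2\Bigr)^{1/2}.
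$$
\end{claim}

\begin{proof}
We use $\sqrt u=\frac1{2\sqrt\pi}\int_0^\infty(1-e^{-tu})t^{-3/2}dt$ and $\EE e^{-u\eta_k}=\exp(-\nu_k(1-e^{-u}))$ for $u\ge0$. By Tonelli's theorem,
$$
\Phi(\nu)=\frac1{2\sqrt\pi}\int\!\!\int_0^\infty\Bigl(1-\exp\Bigl(-\sum_k\nu_k\bigl(1-e^{-tf_k^2}\bigr)\Bigr)\Bigr)\frac{dt}{t^{3/2}}\,d\mu .
$$
The integrand is increasing and concave in $\nu$.

Next take independent Poisson sequences $\eta^{(j)}$ with means $\nu^{(j)}$, and put $G_j=(\sum_k\eta_k^{(j)}f_k^2)^{1/2}$. The sum of the $\eta^{(j)}$ is a Poisson sequence with mean $\sum_j\nu^{(j)}$. By Minkowski's inequality,
$$
\Phi\Bigl(\sum_j\nu^{(j)}\Bigr)=\EE\int\Bigl(\sum_jG_j^2\Bigr)^{1/2}d\mu\ge\Bigl(\sum_j\Bigl(\EE\int G_j\,d\mu\Bigr)^2\Bigr)^{1/2},
$$
as required.
\end{proof}

The substitute for the dyadic blocks is a discrete form of the rising sun lemma of F.~Riesz. A \emph{component} of a set of integers is a maximal interval contained in it.

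\begin{claim}\label{c2}
Let $E\subset\ZZ$ be finite and nonempty. There are finite sets $E=U_0\subset U_1\subset\cdots$ in $\ZZ$ such that every component $I=[u,v]$ of $U_j$ satisfies
\begin{equation}\label{sun}
|I|=4^j|E\cap I|\qquad\text{and}\qquad v-k+1\le4^j|E\cap[k,v]|\quad(k\in I).
\end{equation}
\end{claim}

\begin{proof}
Put $w_j(k)=0$ for $k>\max E$, and define by downward recursion
$$
w_j(k)=\max\{w_j(k+1)-1,0\}+4^j\one_E(k).
$$
Let $U_j=\{k:w_j(k)\ge1\}$. These sets are finite and $U_0=E$. By induction $w_j\le w_{j+1}$, so the sets increase.

On a component $[u,v]$ of $U_j$ the recursion gives
$$
w_j(k)=4^j|E\cap[k,v]|-(v-k).
$$
Thus $w_j(k)\ge1$ is the inequality in (\ref{sun}). Finally, $w_j(u-1)=0$ forces $w_j(u)=1$, which is the equality.
\end{proof}

\begin{claim}\label{c3}
Let $J,N\in\NN$, $\la=4^{J+1}C$ and $E=\{n\in[2N,4N):\|T^nx\|>\la\}$. Then
$$
|E|\le K\,N\la^{-p}J^{-p/2},\qquad\text{where }K=(768\,C^3\tau)^p.
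$$
\end{claim}

\begin{proof}
Assume that $E\ne\emptyset$ and take the sets $U_j$ of Claim \ref{c2}. Since $T$ is ACB, $|E|\le4NC/\la=4^{-J}N$. By (\ref{sun}), each component of $U_J$ has its right endpoint in $E$ and has at most $N$ elements. Hence $U_J\subset[N,4N)$.

Fix $1\le j\le J$ and a component $I$ of $U_j$. Its length is a multiple of $4$. Let $I^-$ and $I^+$ be its left and right halves, and put
$$
A=I^-\setminus U_{j-1},\qquad B=E\cap I^+,\qquad\sigma_I=\frac1{|E\cap I|}.
$$
The set $I\cap U_{j-1}$ is a union of components of $U_{j-1}$ and contains $E\cap I$. So it has $4^{j-1}|E\cap I|=|I|/4$ elements, and therefore $|A|\ge|I|/4$.

The inequality in (\ref{sun}), applied to $I^+$, gives $\sigma_I|B|\ge1/2$. So a Poisson sequence with mean $\sigma_I\one_B$ has a nonzero term with probability at least $1-e^{-1/2}>1/3$. Since $\|f_k\|>\la$ for $k\in B$, we obtain from (\ref{khin}) and part (1) of Lemma \ref{transport}, with $\ell=|I|$, that
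\begin{equation}\label{local}
\frac\la3\le\Phi(\sigma_I\one_B)\le8C\,\Phi(\sigma_I\one_A)\le8C\,\Phi(\sigma_I\one_{I\setminus U_{j-1}}).
\end{equation}

Now let $I$ run over the components of $U_j$. We have the convex combination
$$
\frac1{|E|}\one_{U_j\setminus U_{j-1}}=\sum_I\frac{|E\cap I|}{|E|}\;\sigma_I\one_{I\setminus U_{j-1}}.
$$
By (\ref{local}) and the concavity of $\Phi$,
$$
\Phi\Bigl(\frac1{|E|}\one_{U_j\setminus U_{j-1}}\Bigr)\ge\frac\la{24C}\qquad(1\le j\le J).
$$
The sets $U_j\setminus U_{j-1}$ are disjoint subsets of $[N,4N)$. Claim \ref{c1}, (\ref{khin}) and part (2) of Lemma \ref{transport} now give
$$
\frac{\la\sqrt J}{24C}\le\Phi\Bigl(\frac1{|E|}\one_{[N,4N)}\Bigr)\le32C^2\tau\Bigl(\frac N{|E|}\Bigr)^{1/p},
$$
which is the claim.
\end{proof}

The last step is a stopping time iteration in the manner of John and Nirenberg. For $t\ge1$ define
$$
\varphi(t):=\sup_{\|x\|\le1}\ \sup_{L\in\NN}\frac1L\,\bigl|\{0\le n<L:\|T^nx\|>t\}\bigr|.
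$$

\begin{claim}\label{c4}
$\varphi(st)\le2\varphi(s)\varphi(t)$ for all $s,t\ge1$.
\end{claim}

\begin{proof}
Let $\|x\|\le1$ and $F=\{0\le n<L:\|T^nx\|>s\}$. Then $0\notin F$. If $[u,v]$ is a component of $F$, the vector $s^{-1}T^{u-1}x$ has norm at most $1$. Hence the number of $n\in[u,v]$ with $\|T^nx\|>st$ is at most
$$
(v-u+2)\varphi(t)\le2(v-u+1)\varphi(t).
$$
Sum over the components and use $|F|\le L\varphi(s)$.
\end{proof}

\noindent{\it End of the proof of Theorem \ref{main}.}
Choose $J$ with $KJ^{-p/2}\le1/4$, and let $\la=4^{J+1}C$. If $\|x\|\le1$, then $\|x\|$ and $\|Tx\|$ are less than $\la$. The interval $[2,L)$ is covered by the blocks $[2N,4N)$ with $N\in\{1,2,4,\dots\}$ and $2N<L$, and these $N$ add up to less than $L$. So Claim \ref{c3} gives $\varphi(\la)\le\la^{-p}/4$. By Claim \ref{c4},
$$
2\varphi(\la^m)\le(2\varphi(\la))^m\le2^{-m}\la^{-pm}\qquad(m\in\NN).
$$
Take $r>p$ with $\la^{r-p}<2$. For $\|x\|\le1$ and $L\in\NN$ we conclude that
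$$
\frac1L\sum_{n=0}^{L-1}\|T^nx\|^r\le\la^r+\sum_{m=1}^\infty\la^{(m+1)r}\varphi(\la^m)\le\la^r\sum_{m=0}^\infty\Bigl(\frac{\la^{r-p}}2\Bigr)^m<\infty .
$$
Thus $T$ is $r$-ACB.
\end{proof}

We can now answer Question \ref{q1}.

\begin{corollary}\label{Lp}
Let $1\le p\le2$. Every ACB operator on a closed subspace of a real or complex $L^p$ space is $r$-ACB for some $r>p$. In particular, it is $p$-ACB.
\end{corollary}

\begin{proof}
As a real space, a complex $L^p$ space is isomorphic to a real one. So the subspace has type $p$ and embeds into an $L^1$ space. Apply Theorem \ref{main}, and then H\"older's inequality.
\end{proof}

\begin{remark}
The exponent $r$ in Corollary \ref{Lp} depends only on $p$ and $C$, and it cannot be chosen independently of $C$. Indeed, for $1/r<\alpha<1/p$, the weighted shift in part (2) of Remark \ref{known} is ACB on $\ell^p$ and is not $r$-ACB. The same shifts show that no fixed $\e>0$ works in Theorem \ref{growth}.
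\end{remark}

The embedding into $L^1$ was needed for the concavity of $\Phi$. Our proof does not decide the following.

\begin{question}
Is every ACB operator on an arbitrary space of type $p$ also $p$-ACB?
\end{question}

\section{Duality for the maximal operator}

It is useful to allow a parameter. Let $\Omega$ be a $\sigma$-finite measure space. For functions on $\RR^d\times\Omega$, the averages $\av f_Q$ and the operator $M$ act in the first variable. The classical setting is the case where $\Omega$ is a single point.

The proof below is parallel to that of Theorem \ref{growth}. The functions $g_j$ and $h_j$ play the roles of $\one_{B_j}$ and $\one_{A_j}$. Principal cubes, and their sorting by the size of an average and by generation, are standard devices; see for instance \cite{DLR,Le1}.

\begin{theorem}\label{duality}
Let $Y$ be a Banach function space of finite cotype over $\RR^d\times\Omega$. If $M$ is bounded on $Y$, then $M$ is bounded on $Y'$.
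\end{theorem}

\begin{proof}
Let $m\ge1$ be a bound for $M$ on $Y$, and let $Y$ have cotype $q$ with constant $\gamma$. For disjointly supported functions $h_i\in Y$ this gives
\begin{equation}\label{lower}
\Bigl(\sum_i\|h_i\|^q\Bigr)^{1/q}\le\gamma\Bigl\|\sum_ih_i\Bigr\| .
\end{equation}

There are $3^d$ dyadic grids such that $M$ is pointwise at most $6^d$ times the sum of the corresponding dyadic maximal operators, see \cite[Chapter 3]{HNVW}. Let $\mathcal F$ be a finite subset of one grid, and put $M_{\mathcal F}u=\max_{Q\in\mathcal F}\av u_Q\one_Q$. By monotone convergence, it is enough to prove that
\begin{equation}\label{goal}
\int_{\RR^d\times\Omega}f\,M_{\mathcal F}u\le c(q,\gamma,m)\,\|f\|_Y\|u\|_{Y'}
\end{equation}
for bounded nonnegative $f\in Y$ and $u\in Y'$.

Fix $\omega\in\Omega$, which we omit from the notation. Let $\mathcal S\subset\mathcal F$ be the smallest family that contains the maximal cubes of $\mathcal F$ and, together with a cube $Q$, contains the maximal cubes $R\in\mathcal F$ such that $R\subset Q$ and $\av u_R>2\av u_Q$. Let $E_Q$ be what remains of $Q$ after removing these cubes $R$. The sets $E_Q$, $Q\in\mathcal S$, are pairwise disjoint, and $|E_Q|\ge|Q|/2$.

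If $R\in\mathcal F$ and $Q$ is the smallest cube of $\mathcal S$ containing $R$, then $\av u_R\le2\av u_Q$. Hence $M_{\mathcal F}u\le2\sum_{Q\in\mathcal S}\av u_Q\one_Q$, and
\begin{equation}\label{sparse}
\int_{\RR^d}f\,M_{\mathcal F}u\le2\int_{\RR^d}u\sum_{Q\in\mathcal S}\av f_Q\one_Q .
\end{equation}

Discard from $\mathcal S$ the cubes with $\av f_Q=0$. For each remaining cube, let $\la_Q$ be the integer power of $2$ with $\la_Q\le\av f_Q<2\la_Q$. Let $\mathcal S_j$ be the set of $Q\in\mathcal S$ for which exactly $j$ cubes $R\in\mathcal S$ satisfy $R\supsetneq Q$ and $\la_R=\la_Q$. For $0\le j\le\operatorname{card}\mathcal F$ define
$$
g_j=\max_{Q\in\mathcal S_j}\la_Q\one_Q,\qquad h_j=\sum_{Q\in\mathcal S_j}\la_Q\one_{E_Q},
$$
both being zero if $\mathcal S_j$ is empty. All choices are determined by countably many inequalities between measurable functions of $\omega$. So $g_j$ and $h_j$ are measurable on $\RR^d\times\Omega$. They have the following properties.

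\begin{enumerate}
\item[(a)] $\sum_{Q\in\mathcal S}\av f_Q\one_Q\le4\sum_jg_j$. Indeed, the cubes of $\mathcal S_j$ containing a given point are nested, so their numbers $\la_Q$ are distinct powers of $2$. The sum of these is at most twice the largest.
\item[(b)] $g_{j+1}\le g_j\le Mf$. Indeed, each $Q\in\mathcal S_{j+1}$ lies in some $R\in\mathcal S_j$ with $\la_R=\la_Q$, and always $\la_R\le\av f_R$.
\item[(c)] $\sum_{i\ge j}h_i\le g_j$. Indeed, the $h_i$ have disjoint supports, and $h_i\le g_i\le g_j$ for $i\ge j$.
\item[(d)] $g_j\le2Mh_j$. Indeed, $\av{h_j}_Q\ge\la_Q/2$ for $Q\in\mathcal S_j$.
\end{enumerate}

By (b) and (c), all these functions belong to $Y$. From (d), (\ref{lower}) and (c) we obtain
$$
\Bigl(\sum_{i\ge j}\|g_i\|^q\Bigr)^{1/q}\le2m\Bigl(\sum_{i\ge j}\|h_i\|^q\Bigr)^{1/q}\le2m\gamma\,\|g_j\| .
$$
Lemma \ref{decay} with $D=2m\gamma$, together with (b), gives $\|g_j\|\le D\theta^jm\|f\|$. Integrating (\ref{sparse}) over $\Omega$ and using (a), we arrive at
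$$
\int_{\RR^d\times\Omega}f\,M_{\mathcal F}u\le8\|u\|_{Y'}\sum_j\|g_j\|_Y\le\frac{8Dm}{1-\theta}\,\|f\|_Y\|u\|_{Y'} .
$$
This is (\ref{goal}).
\end{proof}

The example $Y=L^\infty(\RR^d)$ shows that finite cotype cannot be omitted. The answer to Question \ref{q2} follows at once.

\begin{corollary}\label{selfdual}
Let $Y$ be an $r$-convex and $s$-concave Banach function space over $\RR^d$, where $1<r\le s<\infty$. Then $M$ is bounded on $Y$ if and only if it is bounded on $Y'$.
\end{corollary}

\begin{proof}
Both $Y$ and $Y'$ have finite cotype, and $Y''=Y$. Apply Theorem \ref{duality} to each of them.
\end{proof}

A Banach function space $X$ over $\Omega$ has the \emph{Hardy--Littlewood property} if $M$ is bounded on $L^2(\RR;X)$, see \cite{GMT}. By a theorem of Bourgain \cite{Bo} and Rubio de Francia \cite{RdF}, $X$ is a UMD space if and only if both $X$ and $X'$ have this property. The condition on $X'$ can now be replaced by a geometric one.

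\begin{corollary}
A Banach function space is UMD if and only if it has finite cotype and the Hardy--Littlewood property.
\end{corollary}

\begin{proof}
UMD spaces have finite cotype, so both conditions are necessary. Conversely, let $X$ satisfy them. Finite cotype makes $X$ order continuous. So $Y=L^2(\RR;X)$ is a Banach function space over $\RR\times\Omega$, it has finite cotype, and $Y'$ contains $L^2(\RR;X')$ isometrically. By Theorem \ref{duality}, $X'$ has the Hardy--Littlewood property.
\end{proof}

\section{Averaging operators on Musielak--Orlicz spaces}

The other equivalence in Diening's theorem does not extend. We use a weight with a critical exponent, for which every scale contributes the same amount. The weighted shift with $\alpha=1/p$ in \cite{BBMP} fails to be Ces\`aro bounded for a similar reason.

For a weight $a\ge0$ we write $a(S)=\int_Sa$ and $\|f\|_{p,a}=(\int|f|^pa)^{1/p}$.

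\begin{theorem}\label{example}
Let $1<p<q<\infty$. There is a weight $0\le a\in L^1(\RR)$ such that the space $Y$ with norm
$$
\|f\|_Y=\|f\|_q+\|f\|_{p,a}
$$
satisfies condition $\mathcal A$, while $M$ is bounded neither on $Y$ nor on $Y'$.
\end{theorem}

Up to an equivalent norm, $Y$ is the Musielak--Orlicz space of the function $t^q+a(x)t^p$. It is $p$-convex and $q$-concave, and hence superreflexive.

\begin{proof}
Define $s$ and $q'$ by $1/s=1/p-1/q$ and $1/q'=1-1/q$. Choose $0<\beta<\min\{1,s/q'\}$ and put
$$
\rho=2^{-1/\beta}<\frac12,\qquad\kappa=\frac pq+\frac{\beta p}s .
$$
Then $\beta<\kappa<1$. Below, $c$ denotes positive constants depending only on $p$, $q$ and $\beta$.

Let $K_0=[0,1]$. We obtain $K_n$ from $K_{n-1}$ by removing an open middle part of each interval, so that $K_n$ consists of $2^n$ closed intervals of length $\rho^n$. We call these the intervals of stage $n$. The components of $K_{n-1}\setminus K_n$ are the gaps of generation $n$, and they satisfy
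\begin{equation}\label{critical}
\sum_{G\text{ of generation }n}|G|^\beta=(1-2\rho)^\beta\qquad(n\ge1).
\end{equation}
Let $\mu$ be the probability measure on $K=\bigcap K_n$ which gives mass $2^{-n}$ to each interval of stage $n$.

Put $a=|G|^{\kappa-1}$ on each gap $G$ of even generation, and $a=0$ elsewhere. Since $2\rho^\kappa<1$, every interval $\Delta$ of stage $n$ satisfies
\begin{equation}\label{mass}
a(\Delta)\le\sum_{i\ge0}2^i\rho^{(n+i)\kappa}\le c\rho^{n\kappa}.
\end{equation}
In particular $a\in L^1(\RR)$.

\begin{claim}\label{c5}
For every bounded interval $I$ and every $0\le f\in Y$,
$$
\av f_I\,a(I)^{1/p}\le\|f\one_I\|_{p,a}+c\,\mu(I)^{1/s}\|f\one_I\|_q .
$$
\end{claim}

\begin{proof}
If $I$ contains no interval of any stage, then its interior misses $K$. In this case $a$ is almost everywhere constant on $I$, and H\"older's inequality applies.

Otherwise, let $n$ be the least stage of an interval contained in $I$. Then $|I|\ge\rho^n$ and $\mu(I)\ge2^{-n}=\rho^{n\beta}$. Put $P=I\cap K_{\max\{n-1,0\}}$ and $H=I\setminus P$. If $n\ge1$, then $I$ meets at most two intervals of stage $n-1$, and $H$ lies in one component of $\RR\setminus K_{n-1}$. If $n=0$, then $P=[0,1]$ and $a=0$ on $H$. In both cases $a$ is constant on $H$. By (\ref{mass}) and $\kappa<1$,
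$$
|P|\le c\rho^n,\qquad a(P)\le c\rho^{n\kappa},\qquad a(H)\le|H|^\kappa\le|I|^\kappa .
$$
Recall that $\kappa/p=1/q+\beta/s$ and $\beta/s<1/q'$. H\"older's inequality gives
\begin{align*}
\av{f\one_H}_I\,a(H)^{1/p}&\le\|f\one_I\|_{p,a},\\
\av{f\one_P}_I\,a(H)^{1/p}&\le|P|^{1/q'}|I|^{\beta/s-1/q'}\|f\one_I\|_q\le c\rho^{n\beta/s}\|f\one_I\|_q,\\
\av f_I\,a(P)^{1/p}&\le c|I|^{-1/q}\rho^{n\kappa/p}\|f\one_I\|_q\le c\rho^{n\beta/s}\|f\one_I\|_q .
\end{align*}
Adding these three estimates proves the claim.
\end{proof}

Let $\mathcal P$ be a family of disjoint intervals. By Claim \ref{c5} and the inequalities of Minkowski and H\"older,
$$
\Bigl\|\sum_{I\in\mathcal P}\av{|f|}_I\one_I\Bigr\|_{p,a}\le\|f\|_{p,a}+c\Bigl(\sum_{I\in\mathcal P}\mu(I)\Bigr)^{1/s}\|f\|_q\le c\|f\|_Y .
$$
The averaging operator is also a contraction on $L^q$. So $Y$ satisfies condition $\mathcal A$.

Given $J\in\NN$, let $f_J=|G|^{(\beta-1)/q}$ on each gap $G$ of odd generation less than $2J$, and $f_J=0$ elsewhere. Then $\|f_J\|_{p,a}=0$, and (\ref{critical}) gives $\|f_J\|_Y\le J^{1/q}$.

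Let $G$ be a gap of even generation $n\le2J$. It lies in an interval $\Delta$ of stage $n-2$. The middle gap of $\Delta$ has generation $n-1$ and length $(1-2\rho)|\Delta|=|G|/\rho$. Hence $Mf_J\ge\av{f_J}_\Delta\ge c|G|^{(\beta-1)/q}$ on $G$, and
$$
\int_G(Mf_J)^pa\ge c|G|^{(\beta-1)p/q+\kappa}=c|G|^\beta .
$$
By (\ref{critical}), $\|Mf_J\|_Y\ge cJ^{1/p}$. Since $p<q$, the operator $M$ is unbounded on $Y$. By Corollary \ref{selfdual}, it is unbounded on $Y'$ as well.
\end{proof}

\begin{question}
For which weights $a$ is $M$ bounded on $L^q\cap L^p(a)$, where $1<p<q<\infty$?
\end{question}

\end{document}
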